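\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Crit}{\operatorname{Crit}}
\numberwithin{equation}{section}

\begin{document}

\title[The entropy of the isotopy type of a random real curve]{The entropy of the isotopy type \\ of a random real algebraic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

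\begin{abstract}
We determine the exponential growth rate of the number of isotopy types that are typical for a Kostlan random real plane curve of degree $d$. There is a constant $h>0$ such that, with high probability, the curve has one of $e^{(h+o(1))d}$ types, each of probability $e^{-(h+o(1))d}$. This is a probabilistic counterpart of the theorem of Orevkov and Kharlamov that the total number of types is $e^{\Theta(d^2)}$. The constant $h$ is, up to a factor $2\pi$, the entropy per unit area of the unlabelled nesting forest of the nodal lines of the Bargmann--Fock field. Its positivity is a critical phenomenon: at every non-zero level the corresponding entropy per unit area vanishes.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

The first part of Hilbert's sixteenth problem concerns the number and the arrangement of the ovals of a non-singular real plane curve of degree $d$. Its statistical version, in which the curve is drawn at random (see \cite{sarnak,ll}), has been studied intensively over the last fifteen years. The \emph{number} of ovals is now well understood \cite{gw14,gw16,ns16}, and percolation methods give information about their size \cite{bg,bmw}. Less is known about their \emph{arrangement}, that is, about the law of the isotopy type of the curve. A basic question is how many types this law is effectively spread over. Orevkov and Kharlamov \cite{ok} proved that $e^{\Theta(d^2)}$ types exist in degree $d$. Here we count those that typically occur.

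\smallskip
We work with the Kostlan polynomial
\[
P_d(X)=\sum_{i+j+k=d} a_{ijk}\sqrt{\frac{d!}{i!\,j!\,k!}}\;X_0^iX_1^jX_2^k ,
\]
where the $a_{ijk}$ are independent standard Gaussians. Its zero set in $\RP^2$ is a.s.\ a non-singular curve. For $\varepsilon\in(0,1)$, let $N_d(\varepsilon)$ be the smallest cardinality of a set of isotopy types that contains the type of this curve with probability at least $\varepsilon$. Our main theorem has the following consequence.

\begin{corollary}[The number of typical isotopy types]
\label{c:count}
There exist $h\in(0,\infty)$ and $c>0$ such that, for every $\varepsilon\in(0,1)$,
\[
\log N_d(\varepsilon)=hd+O_\varepsilon(d^{1-c}).
\]
\end{corollary}

Three comments may help to place this statement.
\begin{itemize}
\item The rate $h$ does not depend on $\varepsilon$. Capturing one percent of the curves takes, on the exponential scale, as many types as capturing ninety-nine percent.
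\item The bound $N_d(\varepsilon)\le e^{O(d)}$ follows from known results, since the curve has $O(d)$ ovals \cite{gw16,ns16} and $n$ ovals can be arranged in at most $4^n$ ways. What is new is the exponential lower bound and the existence of the rate. We know of no earlier lower bound that is super-polynomial in $d$.
\item The lower bound is not a consequence of there being many ovals. An isotopy type forgets where the ovals are, and if all nests have bounded size then $n$ ovals admit only polynomially many arrangements. Proposition \ref{p:off} exhibits a closely related model in which the exponential rate is zero.
\end{itemize}

The main result (Theorem \ref{t:main}) is an asymptotic equipartition property with a polynomial error term. In this introduction we describe its Euclidean version, which identifies the constant $h$.

\smallskip
Earlier work on the arrangement of random ovals is of three kinds. First, there are results on bounded patterns: Gayet and Welschinger \cite{gw14} showed that each fixed pattern occurs of order $d$ times on average, and Sarnak and Wigman \cite{sw} obtained limiting frequencies of finite nesting trees for band-limited ensembles. Second, Bayraktar and Ki\c{s}isel \cite{bk1,bk2} studied the depth of nests. Third, and closest to our question, Diatta and Lerario \cite{dl} proved that the zero set of $P_d$ on the sphere typically has the type of a curve of degree $O(\sqrt{d\log d})$, which restricts the set of typical types from above.

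\subsection{Nesting forests}
An \emph{oval} is a two-sided closed component of a curve; it bounds a unique disc. The \emph{nesting forest} of a finite family of disjoint ovals has the ovals as vertices, and the parent of an oval is the innermost oval of the family that surrounds it. Ovals without a parent are \emph{roots}. Forests are always considered up to isomorphism, so they are unlabelled and unordered, and $|F|$ denotes the number of vertices of $F$. Two non-singular real curves of the same degree are isotopic in $\RP^2$ if and only if they have the same nesting forest (see, e.g., \cite{ok}).

\smallskip
If $X$ is a random variable with countably many values and mass function $p_X$, we write
\[
\iota(X)=-\log p_X(X)\qquad\text{and}\qquad H(X)=\E[\iota(X)]
\]
for its information content and its entropy.

\subsection{Entropy in the Euclidean setting}
Let $f$ be the Bargmann--Fock field, i.e.\ the centred Gaussian field on $\R^2$ with covariance $K(x,y)=e^{-|x-y|^2/2}$. It is the local limit of $P_d$ on the scale $1/\sqrt d$. For an integer $s\ge1$ let $Q_s=[0,s]^2$, and let $F_s$ be the nesting forest of the ovals of $\{f=0\}$ that are contained in $Q_s$.

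\begin{theorem}[Entropy of the nodal forest]
\label{t:bf}
There exist $h_0\in(0,\infty)$ and $c,C>0$ such that, for all $s\ge1$,
\[
\E\big|\iota(F_s)-h_0s^2\big|\le Cs^{2-c}.
\]
\end{theorem}

Zero is the critical level for the percolation of $f$, and it is the only level at which the entropy is extensive. Let $F_s(\ell)$ be defined as $F_s$, with $\{f=\ell\}$ in place of $\{f=0\}$.

\begin{proposition}[Non-critical levels]
\label{p:off}
For every $\ell\ne0$ we have $H(F_s(\ell))=o(s^2)$.
\end{proposition}

\begin{remark}
At a non-zero level the forest consists mostly of small trees, and only their multiplicities can be read from it. At level zero every point is surrounded by ovals at all scales. The proof shows that the ancestors of an oval then record its position well enough for almost nothing to be lost, per unit area, when positions are forgotten on large scales.
\end{remark}

\section{An equipartition theorem for isotopy types}
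\label{s:main}

\subsection{The theorem}
Let $T_d$ be the nesting forest of the ovals of $\{P_d=0\}\subset\RP^2$.

\begin{theorem}[Equipartition for Kostlan curves]
\label{t:main}
Let $h=2\pi h_0$, with $h_0>0$ as in Theorem \ref{t:bf}. There exist $c,C>0$ such that, for all $d\ge1$,
\[
\E\big|\iota(T_d)-hd\big|\le Cd^{1-c}.
\]
In particular $H(T_d)=hd+O(d^{1-c})$.
\end{theorem}

The factor $2\pi$ is the area of $\RP^2$. Besides Corollary \ref{c:count}, the theorem shows that a family of types is negligible as soon as it is small, whatever its description.

\begin{corollary}[Small families are atypical]
\label{c:small}
For every $\delta>0$, any set of at most $e^{(h-\delta)d}$ isotopy types has probability $O_\delta(d^{-c})$.
\end{corollary}

\begin{remark}
Since rigid isotopy is finer than isotopy, Corollary \ref{c:small} also holds for rigid isotopy classes. We do not prove a matching upper bound for these, and we do not compute the value of $h$.
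\end{remark}

\subsection{Proof sketch}
Cut a large region into well-separated squares of side $s$. The forests in these squares are almost independent in total variation. To pass between the list of these forests and the forest of the whole region, in either direction, it is essentially enough to say what happens to their roots. By the Russo--Seymour--Welsh estimates a square has only $O(s^{2-a})$ roots, for some $a>0$. Information is therefore additive up to a polynomially small relative error. This gives
\begin{equation}
\label{e:rate}
\big|s^{-2}H(F_s)-h_0\big|\le Cs^{-a/2}
\end{equation}
for some $h_0\ge0$, and it reduces Theorem \ref{t:main} to Theorem \ref{t:bf}.

\smallskip
The main difficulty is to show that $h_0>0$. By \eqref{e:rate} it suffices to prove, for each $\varepsilon>0$, that $H(F_S)\ge S^{2-\varepsilon}$ for arbitrarily large $S$. Pointing to one vertex of $F_S$ costs $O(\log S)$. So we look for many almost independent ovals, of diameter a small power of $S$, whose subtrees each carry more information than this. We take ovals that bound a nodal domain with many large holes. The Euler characteristic of $\{f\ge0\}$ in a hole can be read from the unlabelled tree. It is also a sum of local terms, so its law is spread over polynomially many values. Each hole thus contributes a fixed multiple of $\log S$, and enough holes outweigh the cost of the pointer.

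\section{Core of the proof: the Bargmann--Fock field}
\label{s:core}

In this section we prove Theorem \ref{t:bf} from four lemmas, which are established in Section \ref{s:aux} and Appendix \ref{s:coding}. Constants $c,C>0$ may change from line to line.

\subsection{Preliminaries and auxiliary lemmas}
A \emph{cell} is a vertex, an open edge or an open face of the lattice $\Z^2$. A \emph{lattice set} is a finite union of closed unit squares of this lattice. Let $g$ be smooth near a lattice set $D$. A \emph{stratified critical point} of $g$ is a point of $D$ at which the derivative of $g$ along the cell containing it vanishes; every vertex is one. We write $[g]_D$ for the class of $\{g>0\}\cap D$ under isotopies of $D$ that preserve each cell. Note that $F_s$ is a function of $[f]_{Q_s}$. We use the following known results.

\begin{enumerate}
\item[(F1)] \emph{Isotopy} \cite[Lemma 5.7 and Corollary 5.8]{bmr}. If no function on the segment from $g$ to $g'$ has a stratified critical point in $D$ with value $0$, then $[g]_D=[g']_D$. For the fields below, $[g]_D$ is a random variable with countably many values.

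\item[(F2)] \emph{Moments} \cite[Theorem 1.2 and Remark 1.3]{gs}. The number $\Crit(z)$ of stratified critical points of $f$ in a closed unit square $z$ has finite moments of all orders. The number of critical points of $P_d|_{\mathbb S^2}$ in a ball of radius $1/\sqrt d$ has a second moment bounded uniformly in $d$.

\item[(F3)] \emph{Crossings} \cite[Theorem 1.1]{bg}. The probability that $\{f>0\}$ crosses a rectangle lengthwise is bounded below by a positive constant depending only on the aspect ratio. Increasing crossing events are positively correlated (\cite{pitt}; see also \cite[Section 2.2.4]{bmr}), so the same holds for circuits in rectangular annuli. By symmetry all this applies to $\{f<0\}$ too.

\item[(F4)] \emph{Strong mixing} \cite[Corollary 1.2 and Remark 1.4]{bmr}. If $z,z'$ are unit squares at distance $\rho$, then events determined by $[f+\ell]_z$ and $[f+\ell]_{z'}$ respectively have covariance at most $Ce^{-c\rho^2}$ in absolute value, uniformly in $\ell\in\R$.
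\end{enumerate}

Each oval is the outer boundary of a nodal domain, which contains a local extremum. Together with Rolle's theorem on the edges, this shows that at most $C\Crit(z)$ ovals meet $z$, at any level. In particular $\E|F_s|^2\le Cs^4$.

\smallskip
Since a forest takes exponentially many values, we need independence in total variation, which is stronger than (F4). Call a smooth centred Gaussian field $g$ \emph{$A$-regular} on $D$ if its covariance kernel has $C^{12}(D\times D)$-norm at most $A$, and the covariance matrix of $(g(x),\nabla g(x))$ is at least $A^{-1}I$ for all $x\in D$.

\begin{lemma}[Comparison]
\label{l:compare}
Let $D$ be a lattice set made of $N$ squares. Let $g,g'$ be smooth centred Gaussian fields near $D$, with $g$ $A$-regular, whose covariance kernels differ by at most $\delta$ in $C^{12}(D\times D)$. Then the laws of $[g]_D$ and $[g']_D$ are within $C_AN^2\delta^{1/5}$ in total variation.

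In particular, let $D_1,\dots,D_m$ be lattice sets at mutual distances at least $w\geq 1$, with $N$ squares in total. Then the joint law of the $[f]_{D_i}$ is within $CN^2e^{-cw^2}$ of the product of its marginals.
\end{lemma}

\begin{lemma}[Few roots]
\label{l:roots}
There exists $a\in(0,1/2]$ such that the expected number of roots of $F_s$ is at most $Cs^{2-a}$.
\end{lemma}

For a finite union $U$ of cells, let $\chi(U)$ be the compactly supported Euler characteristic of $\{f\ge0\}\cap U$. It is additive in $U$, and it is the usual Euler characteristic when $U$ is compact.

\begin{lemma}[Fluctuations of the Euler characteristic]
\label{l:euler}
If $U$ consists of $N$ cells then $\Var\chi(U)\le CN$. Moreover there exists $c>0$ such that, for all large $u$ and every interval $I$ of length $2u$, we have $\prob[\chi(Q_u)\in I]\le1-c$.
\end{lemma}

By \emph{pieces} of a forest $T$ we mean disjoint sets of vertices, each closed under taking descendants, regarded as forests.

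\begin{lemma}[Coding]
\label{l:coding}
The following hold for random forests.
\begin{enumerate}
\item $\E[\iota(F)]\le C\,\E[1+|F|]$ and $\E[\iota(F)^2]\le C\,\E[(1+|F|)^2]$.
\item For tuples $\mathbf F=(F^1,\dots,F^m)$ and $\mathbf G=(G^1,\dots,G^m)$,
\[
\E|\iota(\mathbf F)-\iota(\mathbf G)|\le Cm+C\sum_{i}\E\big[(|F^i|+|G^i|)\one_{F^i\ne G^i}\big].
\]
\item Suppose that $F^1,\dots,F^m$ are pieces of $T$, that they have $r$ roots in total, and that $b$ vertices of $T$ lie in no piece. Then
\[
\E|\iota(T)-\iota(\mathbf F)|\le C\,\E\big[(1+r+b)\log(2+m+|T|)\big].
\]
\end{enumerate}
\end{lemma}

\subsection{Existence of the entropy density}
\label{ss:exist}
We state the additivity of information in a form that will also apply to $\RP^2$. Write $\theta_s=s^{-2}H(F_s)$, which is bounded by Lemma \ref{l:coding}(1).

\begin{proposition}
\label{p:add}
Let $V\ge s^2\geq 4$. Let $T$ be a random forest with pieces $F^1,\dots,F^m$, and let $b$ be the number of vertices in no piece. Assume that:
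\begin{enumerate}
\item[(a)] $|ms^2-V|\le C_0Vs^{-1/2}$ and $\E[b]\le C_0Vs^{-1/2}$;
\item[(b)] $\E|T|^2\le C_0V^2$ and $\E|F^i|^2\le C_0s^4$ for all $i$;
\item[(c)] there are independent copies $G^1,\dots,G^m$ of $F_s$ with $\prob[F^i\ne G^i]\le C_0/s$ for all $i$.
\end{enumerate}
Then, with $C$ depending only on $C_0$,
\[
\E|\iota(T)-\theta_sV|\le C\big(Vs^{-a}\log V+s\sqrt V\big).
\]
\end{proposition}

\begin{proof}
By (b), (c) and the Cauchy--Schwarz inequality,
\begin{equation}
\label{e:mismatch}
\sum_i\E\big[(|F^i|+|G^i|)\one_{F^i\ne G^i}\big]\le Cms^{3/2}\le CVs^{-1/2}.
\end{equation}
With Lemma \ref{l:roots}, this shows that the total number $r$ of roots of the pieces satisfies $\E[r]\le CVs^{-a}$. We have $r+b\le|T|$ and $\log(2+m+|T|)\le C\log V+|T|/V^2$. Hence Lemma \ref{l:coding}(3) gives
\[
\E|\iota(T)-\iota(\mathbf F)|\le CVs^{-a}\log V .
\]
Next, Lemma \ref{l:coding}(2) and \eqref{e:mismatch} give $\E|\iota(\mathbf F)-\iota(\mathbf G)|\le CVs^{-1/2}$. Finally, $\iota(\mathbf G)=\sum_i\iota(G^i)$ has mean $ms^2\theta_s=\theta_sV+O(Vs^{-1/2})$, and by Lemma \ref{l:coding}(1) its variance is at most $Cms^4\le Cs^2V$.
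\end{proof}

Let $S$ and $s$ be large integers with $S^{1/4}\le s\le S^{1/2}$, and set $w=\lceil\sqrt s\rceil$. Place $m=\lfloor S/(s+w)\rfloor^2$ lattice translates of $Q_s$, which we call \emph{boxes}, inside $Q_S$ at mutual distances at least $w$. The ovals contained in the $i$-th box form a piece $F^i$ of $T=F_S$. We check the hypotheses of Proposition \ref{p:add} with $V=S^2$.

Hypothesis (b) follows from (F2), hypothesis (c) follows from Lemma \ref{l:compare}, and the first half of (a) is clear. To bound $b$, consider an oval contained in no box, and the nodal domain of which it is the outer boundary. Either this domain avoids all the boxes, and then it contains a critical point outside the boxes, or it meets the boundary of a box. Therefore
\begin{equation}
\label{e:b}
b\le\#\{\text{critical points outside the boxes}\}+\sum_{\text{boxes }B}\big(1+\#\{\text{zeros on }\partial B\}\big),
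\end{equation}
where critical points are counted in $Q_S$. By the Kac--Rice formula, $\E[b]\le C(S^2-ms^2+ms)\le CVs^{-1/2}$.

Since $s\sqrt V\le V/s$, the proposition yields
\begin{equation}
\label{e:step}
\E\big|S^{-2}\iota(F_S)-\theta_s\big|\le Cs^{-a/2},\qquad\text{and so}\qquad|\theta_S-\theta_s|\le Cs^{-a/2}.
\end{equation}
It follows that $\theta$ converges along the sequence $s,s^2,s^4,\dots$, to a limit within $Cs^{-a/2}$ of $\theta_s$. For large $S$ the interval $[S^{1/4},S^{1/2}]$ contains a term of any given such sequence, so by \eqref{e:step} the limit does not depend on $s$. We call it $h_0$. This proves \eqref{e:rate}. Combining \eqref{e:rate} with the first half of \eqref{e:step}, for $s=\lfloor\sqrt S\rfloor$, proves all of Theorem \ref{t:bf} except that $h_0>0$.

\subsection{Positivity of the entropy density}
\label{ss:positive}

Fix an integer $J\ge2$. Let $k$ be a large integer and set $L=k^4$. For $1\le j\le J$ let $B_j(r)$ be the closed square with centre $(12jL,0)$ and side $2rL$. Define
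\[
R=[6L,(12J+6)L]\times[-6L,6L],\qquad R^+=R+[-L,L]^2,\qquad O=R^+\setminus\bigcup_j\mathring B_j(2),
\]
and let $\omega=[f]_O$. Let $\calG$ be the event that:
\begin{itemize}
\item $\{f>0\}$ contains a circuit around each of the annuli $B_j(3)\setminus B_j(2)$ and $R^+\setminus R$;
\item $\{f<0\}$ contains a circuit around each annulus $B_j(5)\setminus B_j(4)$ and, for each $j<J$, a horizontal crossing of $[(12j+4)L,(12j+8)L]\times[-L,L]$.
\end{itemize}
This event is determined by $\omega$. The two requirements concern sets at distance $L$ from each other, and by (F3) each has probability bounded below in terms of $J$. By Lemma \ref{l:compare} there is therefore $p_J>0$ such that
\[
p:=\prob[\calG]\ge p_J\qquad\text{for all large }k .
\]

On $\calG$ the negative circuits and crossings lie in a single component $\Omega$ of $\{f<0\}$, and the positive circuits confine $\Omega$ to $O$. Let $\gamma$ be the outer boundary of $\Omega$, and let $\tau$ be the tree formed by $\gamma$ and all the ovals that it surrounds. Off $\calG$ let $\tau$ be empty. Then $\tau$ is a function of $[f]_{R^+}$.

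\begin{proposition}
\label{p:block}
For all large $k$ we have $H(\tau)\ge pJ\log k-C_J$.
\end{proposition}

\begin{proof}
\emph{Reading Euler characteristics from the tree.} Suppose that $\calG$ holds. The children of $\gamma$ are the boundaries of the holes of $\Omega$. The square $B_j(2)$ lies in one of these holes, a closed disc $\Delta_j$. This disc avoids the negative circuit around $B_j(4)$, so $\Delta_j\subset B_j(5)$, and the $\Delta_j$ are distinct. Let $\tau_j$ be the subtree rooted at $\partial\Delta_j$. Every other hole is contained in $O$, so the corresponding subtrees are determined by $\omega$. Hence the pair $(\tau,\omega)$ determines the multiset $\{\tau_1,\dots,\tau_J\}$.

Let $X_j$ be the number of vertices of $\tau_j$ at even depth minus the number at odd depth, the root having depth $0$. The field is positive just inside $\partial\Delta_j$. So the components of $\{f\ge0\}\cap\Delta_j$ correspond to the vertices at even depth, and each has Euler characteristic equal to one minus the number of children of its vertex. Thus $X_j$ is the Euler characteristic of $\{f\ge0\}\cap\Delta_j$. By additivity,
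\begin{equation}
\label{e:X}
X_j=\chi(\mathring B_j(2))+W_j ,
\end{equation}
where $W_j$, the Euler characteristic of $\{f\ge0\}\cap\Delta_j\cap O$, is a function of $\omega$.

\smallskip
\emph{Isolating an independent part.} We no longer assume $\calG$. Divide $B_j(2)$ into $16k^2$ squares of side $k^3$, and shrink each to the concentric closed square of side $u=k^3-2k$. Let $Y_j$ be the sum of $\chi$ over the shrunken squares, and write
\begin{equation}
\label{e:YZ}
\chi(\mathring B_j(2))=Y_j+Z_j .
\end{equation}
The variable $Z_j$ involves $O(k^6)$ cells, so $\Var Z_j\le Ck^6$ by Lemma \ref{l:euler}.

The set $O$ and all the shrunken squares are at mutual distances at least $k$. Apply Lemma \ref{l:compare}, and couple conditionally on $\omega$. We obtain variables $Y_1',\dots,Y_J'$, independent of each other and of $\omega$, each a sum of $16k^2$ independent copies of $\chi(Q_u)$, such that $\prob[Y_j\ne Y_j']\le C_Jk^Ce^{-ck^2}$. By (F2), $\E|Y_j-Y_j'|\le1$ for large $k$.

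Set $U_j=\lfloor Y_j'/k^3\rfloor$. Recall the Kolmogorov--Rogozin inequality \cite[Chapter III]{petrov}: if each of $n$ independent variables gives mass at most $1-c$ to every interval of length $\lambda$, then their sum gives mass at most $C/\sqrt{cn}$ to every such interval. As $k^3\le2u$, Lemma \ref{l:euler} shows that every value of $U_j$ has probability at most $C/k$. Let $U=(U_1,\dots,U_J)$ on $\calG$, and let $U$ be empty otherwise. By independence,
\begin{equation}
\label{e:lower}
H(U\mid\omega)\ge pJ(\log k-C).
\end{equation}

\smallskip
\emph{Recovering this part from the tree.} The integers
\[
D_j=U_j-\big\lfloor(Y_j+Z_j-\E Z_j)/k^3\big\rfloor
\]
satisfy $\E|D_j|\le C$, and hence $H(D_j)\le C$. On $\calG$, the pair $(\tau,\omega)$ and one permutation of $\{1,\dots,J\}$ determine $(X_1,\dots,X_J)$. By \eqref{e:X} and \eqref{e:YZ} they determine each $Y_j+Z_j$, and together with the $D_j$ they determine $U$. Therefore
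\[
H(U\mid\omega)\le H(\tau)+\log J!+CJ .
\]
Comparing with \eqref{e:lower} gives the result.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:bf}]
Fix an integer $n>16/a$, and set $J=3n+1$ and $S=k^n$. Place $M\ge c_JS^2/k^8$ lattice translates of $R^+$ inside $Q_S$ at mutual distances at least $k$. Let $\tau^1,\dots,\tau^M$ be the corresponding copies of $\tau$. By Lemma \ref{l:compare} they agree with independent copies of $\tau$ outside an event of probability $CS^4e^{-ck^2}$. So Lemma \ref{l:coding}(2), (F2) and Proposition \ref{p:block} give, for large $k$,
\[
H(\tau^1,\dots,\tau^M)\ge M\big(pJ\log k-C_J\big).
\]

On the other hand, each non-empty $\tau^i$ is the subtree below a vertex of $F_S$. Given $F_S$, the tuple is therefore specified by saying which $\tau^i$ are non-empty and naming one vertex for each of these. Since $\log(1+|F_S|)\le3\log S+(1+|F_S|)/S^3$,
\[
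H(\tau^1,\dots,\tau^M\mid F_S)\le M\log2+\sum_i\E\big[\one_{\tau^i\ne\emptyset}\log(1+|F_S|)\big]\le M\big(3pn\log k+C\big).
\]
Subtracting, and using $J-3n=1$ and $p\ge p_J$, we find that for large $k$
\[
H(F_S)\ge M(p_J\log k-C_J)\ge M\ge c_JS^{2-8/n}.
\]
By \eqref{e:rate}, $h_0\ge c_JS^{-8/n}-CS^{-a/2}$. This is positive for large $k$, because $8/n<a/2$.
\end{proof}

\section{Proofs of the auxiliary lemmas}
\label{s:aux}

\subsection{Stability and coupling: Proof of Lemma \ref{l:compare}}
We start with a version of the stability estimate of Nazarov and Sodin \cite{ns16}.

\begin{lemma}
\label{l:stable}
Let $g$ be $A$-regular on a lattice set $D$ made of $N$ squares, and let $\ell\in\R$ and $\eta\in(0,1)$. With probability at least $1-C_AN\eta^{1/2}$, every smooth $g'$ with $\|g'-g\|_{C^1(D)}\le\eta$ satisfies $[g'+\ell]_D=[g+\ell]_D$.
\end{lemma}

\begin{proof}
By the Sobolev embedding, $\E\|g\|_{C^2(z)}^2\le C_A$ for each square $z$ of $D$. Hence $\|g\|_{C^2(D)}\le\eta^{-1/4}$ outside an event of probability $C_AN\eta^{1/2}$. Suppose that this bound holds and that the conclusion fails. By (F1) there are a cell $e$, of dimension $j\le2$, and a point $x\in e$ at which $|g+\ell|$ and the norm of the gradient of $g$ along $e$ are at most $\eta$. Both are then at most $C\eta$ on the part of $e$ within distance $\eta^{5/4}$ of $x$, a set of $j$-dimensional measure at least $c\eta^{5j/4}$.

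The value and the gradient along $e$ have a bounded joint density. So the subset of $e$ on which both are at most $C\eta$ has expected measure at most $C_A\eta^{j+1}$. By Markov's inequality, the above occurs in a given cell with probability at most $C_A\eta^{1-j/4}\le C_A\eta^{1/2}$. It remains to sum over the cells.
\end{proof}

The next proof couples two fields with close covariances, as is done for stationary fields in \cite{bm}.

\begin{proof}[Proof of Lemma \ref{l:compare}]
We may assume $\delta<1$. Regard $g$ and $g'$ as Gaussian vectors in the Hilbert space $\mathcal H=\bigoplus_zH^3(z)$, where $z$ runs over the squares of $D$. Let $\Sigma$ and $\Sigma'$ be their covariance operators.

For each pair $(z,z')$, extend the difference of the two kernels from $z\times z'$ to a periodic function on $\R^4$, with a fixed period and with $C^{12}$-norm at most $C\delta$. Its Fourier coefficient at $(\nu,\nu')\in\Z^2\times\Z^2$ is $O(\delta(1+|\nu|+|\nu'|)^{-12})$. The corresponding rank-one operator has trace norm $O((1+|\nu|)^3(1+|\nu'|)^3)$. Summing over frequencies and over the $N^2$ pairs, we get $\|\Sigma-\Sigma'\|_{\rm tr}\le CN^2\delta$.

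Realise the two vectors as $\Sigma^{1/2}\xi$ and $(\Sigma')^{1/2}\xi$, with the same white noise $\xi$ on $\mathcal H$. The Sobolev embedding and the Powers--St{\o}rmer inequality \cite[Lemma 4.1]{ps} give
\[
\E\|g-g'\|_{C^1(D)}^2\le C\,\|\Sigma^{1/2}-(\Sigma')^{1/2}\|_{\rm HS}^2\le C\,\|\Sigma-\Sigma'\|_{\rm tr}\le CN^2\delta .
\]
By Lemma \ref{l:stable}, the classes differ with probability at most $CN^2\delta\eta^{-2}+C_AN\eta^{1/2}$. Choosing $\eta=\delta^{2/5}$ proves the first statement.

For the second, take $g=f$, and let $g'$ be given by independent copies of $f$ near the different $D_i$. Then $\delta\le Ce^{-cw^2}$.
\end{proof}

\subsection{Counting roots: Proof of Lemma \ref{l:roots}}
Let $z\subset Q_s$ be a unit square at a large distance $\rho$ from $\partial Q_s$. Let $A(r,r')$ be the square annulus with half-sides $r<r'$ centred at a corner of $z$. Suppose that, for some $2\le r\le\rho/8$, there is a positive circuit in $A(r,2r)$ and a negative circuit in $A(3r,4r)$. The outer boundary of the nodal domain containing the first circuit is then an oval in $Q_s$ that surrounds $z$. In this case no oval meeting $z$ is a root of $F_s$.

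Let $r$ range over the powers of $8$ in $[\sqrt\rho,\rho/8]$. There are at least $c\log\rho$ of them, and all the annuli involved are at mutual distances at least $\sqrt\rho$. By (F3) and Lemma \ref{l:compare}, the probability that some root meets $z$ is at most
\[
(1-c)^{c\log\rho}+C\rho^4e^{-c\rho}\le C(1+\rho)^{-2a}
\]
for some $a\in(0,1/2]$. After increasing $C$, the last bound holds for all $\rho\geq0$. By (F2) and the Cauchy--Schwarz inequality, the expected number of roots meeting $z$ is at most $C(1+\rho)^{-a}$. Summing over $z$ gives $Cs^{2-a}$. \qed

\subsection{The Euler characteristic: Proof of Lemma \ref{l:euler}}
A central limit theorem for $\chi(Q_u)$ is proved in \cite{el}. We give a direct proof of the weaker facts that we need. The second part uses a small shift of the level, as in \cite{bmm}.

\smallskip
Let $\chi_\ell$ be defined as $\chi$, with $f+\ell$ in place of $f$. If $e$ is a cell of the unit square $z$, then $\chi_\ell(e)$ is a function of $[f+\ell]_z$. Also $|\chi_\ell(e)|\le C\Crit(z)$, because each component and each hole of the excursion set, in $z$ or in one of its sides, contains a stratified critical point.

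Variables with strong mixing coefficient $\alpha$ satisfy $|\mathrm{Cov}(X,Y)|\le C\alpha^{1/2}\|X\|_4\|Y\|_4$ (see \cite[Theorem 17.2.2]{il}). By (F2) and (F4), the covariances of the $\chi_\ell(e)$ are therefore summable. Hence $\Var\chi_\ell(U)\le CN$ uniformly in $\ell$, which proves the first statement.

\smallskip
For the second, the formula for the expected Euler characteristic \cite[Section 11.7]{at} reads
\[
\E\chi_\ell(Q_u)=-(2\pi)^{-3/2}u^2\ell e^{-\ell^2/2}+\pi^{-1}ue^{-\ell^2/2}+\prob[f(0)\ge-\ell].
\]
Take $\ell=\beta/u$. The means of $\chi_0(Q_u)$ and $\chi_\ell(Q_u)$ then differ by $(2\pi)^{-3/2}\beta u+O_\beta(1)$, while both standard deviations are at most $Cu$. Fix $\beta$ large. By Chebyshev's inequality, for large $u$ there are intervals $I_0$ and $I_1$, more than $2u$ apart, with
\[
\prob[\chi_0(Q_u)\in I_0]\ge3/4\qquad\text{and}\qquad\prob[\chi_\ell(Q_u)\in I_1]\ge3/4 .
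\]

Let $\phi(x)=(2\pi)^{-1}\int_{[-u,2u]^2}K(x,y)\,dy$. Its Cameron--Martin norm satisfies $\|\phi\|^2\le9u^2/(2\pi)\le2u^2$, and $\|\phi-1\|_{C^1(Q_u)}\le Ce^{-cu^2}$. By Lemma \ref{l:stable}, for large $u$ the Euler characteristic of $\{f+\ell\phi\ge0\}\cap Q_u$ lies in $I_1$ with probability at least $1/2$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\prob[f+\ell\phi\in E]^2\le e^{\ell^2\|\phi\|^2}\,\prob[f\in E]
\]
for every measurable $E$. Hence $\prob[\chi(Q_u)\in I_1]\ge e^{-2\beta^2}/4$. An interval of length $2u$ misses $I_0$ or $I_1$, and the lemma follows. \qed

\section{Proof of the main theorem: from the plane to the projective plane}
\label{s:proof}

We apply Proposition \ref{p:add} to $T=T_d$, for large $d$, with
\[
V=2\pi d\qquad\text{and}\qquad s=\lfloor d^{1/30}\rfloor .
\]
On the unit sphere the covariance of $P_d$ is $\langle X,Y\rangle^d$, so its law is invariant under rotations.

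\subsection{Packing the projective plane with boxes}
For a rotation $\mathcal R$ of $\R^3$, consider the chart
\[
\psi(x)=\mathcal R\,\frac{(1,x/\sqrt d)}{(1+|x|^2/d)^{1/2}},\qquad x\in\R^2 ,
\]
and call the image of $\psi(Q_s)$ in $\RP^2$ a \emph{box}. It has area $(s^2/d)(1+O(s^2/d))$ and perimeter $O(s/\sqrt d)$.

Remove from the upper hemisphere the points within distance $d^{-1/4}$ of the pole or of the equator. Cut the rest into bands of latitude of width $(s+2\sqrt s)/\sqrt d$, and place boxes along each band with the same spacing. Circles of latitude there have geodesic curvature $O(d^{1/4})$. So a box deviates from a latitude--longitude rectangle by $O(s^2d^{-3/4})$, which is $o(\sqrt{s/d})$. We obtain charts $\psi_1,\dots,\psi_m$, with
\[
m=Vs^{-2}\big(1+O(s^{-1/2})\big),
\]
whose boxes are at mutual distances at least $\sqrt{s/d}$ in $\RP^2$.

Let $F^i$ be the nesting forest of the ovals contained in the $i$-th box. A box is a disc, so it contains the disc bounded by any such oval. Hence the $F^i$ are pieces of $T_d$. Moreover $F^i$ is a function of $[g_i]_{Q_s}$, where $g_i=P_d\circ\psi_i$.

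\subsection{Completing the proof of Theorem \ref{t:main}}
We check the three hypotheses of Proposition \ref{p:add}.

\smallskip
(a) The bound \eqref{e:b} holds in $\RP^2$ with the same proof. By the Kac--Rice formula, $P_d|_{\mathbb S^2}$ has on average $O(d)$ critical points per unit area, and $O(\sqrt d)$ zeros per unit length of any curve. The complement of the boxes has area $O(s^{-1/2})$. Hence $\E[b]\le C(ds^{-1/2}+ms)\le CVs^{-1/2}$.

\smallskip
(b) The number of ovals in $\RP^2$, or in a box, is at most the number of critical points there. Cover by balls of radius $1/\sqrt d$, and apply (F2) and Minkowski's inequality.

\smallskip
(c) For $i\ne j$ and $x,y\in Q_s$ we have $|\langle\psi_i(x),\psi_j(y)\rangle|\le\cos\sqrt{s/d}$. The covariance between $g_i$ and $g_j$ therefore has $C^{12}$-norm at most $d^Ce^{-cs}$. Regard the $g_i$ as a single field on $m$ disjoint translates of $Q_s$. The covariance kernel $K_d$ of each $g_i$ satisfies
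\begin{align*}
\log K_d(x,y)&=d\log\Big(1+\frac{x\cdot y}d\Big)-\frac d2\log\Big(1+\frac{|x|^2}d\Big)-\frac d2\log\Big(1+\frac{|y|^2}d\Big)\\
&=-\tfrac12|x-y|^2+O(s^4/d),
\end{align*}
where the error is measured in $C^{12}(Q_s\times Q_s)$. Thus $\|K_d-K\|_{C^{12}}\le Cs^4/d$, and all the fields considered are $A$-regular for an absolute constant $A$.

We now use Lemma \ref{l:compare} twice. First, the joint law of the $F^i$ is within $d^Ce^{-cs}$ of the product of its marginals. Second, the law of each $F^i$ is within $Cs^4(s^4/d)^{1/5}\le C/s$ of the law of $F_s$. Composing the first coupling with independent copies of the second gives (c).

\smallskip
Proposition \ref{p:add} and \eqref{e:rate} now yield
\[
\E\big|\iota(T_d)-2\pi h_0d\big|\le C\big(ds^{-a}\log d+s\sqrt d+ds^{-a/2}\big)\le Cd^{1-a/60},
\]
which proves Theorem \ref{t:main}. \qed

\section{Proofs of the remaining statements}
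\label{s:cons}

\subsection{Counting typical types}

\begin{proof}[Proof of Corollaries \ref{c:count} and \ref{c:small}]
For $t>0$ let $\mathcal T_t$ be the set of types whose probability lies in $[e^{-hd-t},e^{-hd+t}]$. It has at most $e^{hd+t}$ elements. By Theorem \ref{t:main} and Markov's inequality, $\prob[T_d\notin\mathcal T_t]\le Cd^{1-c}/t$. Hence every set $\mathcal S$ of types satisfies
\begin{equation}
\label{e:S}
\prob[T_d\in\mathcal S]\le|\mathcal S|\,e^{-hd+t}+Cd^{1-c}/t .
\end{equation}
Taking $t=\delta d/2$ gives Corollary \ref{c:small}.

Now take $t=2Cd^{1-c}/\min(\varepsilon,1-\varepsilon)$. Then $\mathcal T_t$ has probability at least $\varepsilon$, so $N_d(\varepsilon)\le e^{hd+t}$. Also \eqref{e:S} gives $N_d(\varepsilon)\ge\frac\varepsilon2e^{hd-t}$. This is Corollary \ref{c:count}.
\end{proof}

\subsection{Non-critical levels}

\begin{proof}[Proof of Proposition \ref{p:off}]
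By symmetry we may assume $\ell<0$. Rivera and Vanneuville \cite{rv} proved that $\{f\ge\ell/2\}$ a.s.\ has an unbounded component. This component lies outside every oval of $\{f=\ell\}$. Let $z$ be a unit square, and join it to this component by a segment. Every oval that meets or surrounds $z$ meets $z$ or the segment, so there are finitely many such ovals. Let $n_z<\infty$ be the total number of ovals in the closed discs that they bound.

Fix $t\geq1$. If an oval meeting $z$ belongs to a tree of $F_s(\ell)$ with more than $t$ vertices, then $n_z>t$. The expected number of vertices in such trees is therefore at most $C\epsilon(t)s^2$, where
\[
\epsilon(t)=\E\big[\Crit(z)\one_{n_z>t}\big]\longrightarrow0\qquad\text{as }t\to\infty .
\]
By Lemma \ref{l:coding}(1), the forest formed by these trees has entropy at most $C(1+\epsilon(t)s^2)$. The rest of $F_s(\ell)$ is described by the multiplicities of the finitely many trees with at most $t$ vertices. Each multiplicity is a non-negative integer of mean $O(s^2)$, and so has entropy $O(\log s)$. Thus $\limsup_s s^{-2}H(F_s(\ell))\le C\epsilon(t)$ for every $t$.
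\end{proof}

\appendix
\section{Coding estimates}
\label{s:coding}

Fix a countable set of messages, with costs $\lambda(\mu)$ such that $\sum_\mu e^{-\lambda(\mu)}\le1$. We say that $Y$ can be \emph{described from $X$ at cost $\Lambda$} if, for a fixed map $\Phi$, there is a.s.\ a message $\mu$ with $Y=\Phi(X,\mu)$ and $\lambda(\mu)\le\Lambda$. The following is a standard consequence of Kraft's inequality, often attributed to Barron (compare \cite[Section 5.10]{ct}).

\begin{lemma}
\label{l:barron}
If $Y$ can be described from $X$ at cost $\Lambda$, then
\[
\prob[\iota(Y)>\iota(X)+\Lambda+t]\le e^{-t}\qquad\text{for all }t\ge0 .
\]
If moreover $X$ can be described from $Y$ at cost $\Lambda'$, then $\E|\iota(X)-\iota(Y)|\le\E\Lambda+\E\Lambda'+2$.
\end{lemma}

\begin{proof}
Let $\mu$ be a cheapest message with $Y=\Phi(X,\mu)$, chosen as a function of $(X,Y)$. Then $\iota(Y)\le\iota(X,\mu)$, and
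\[
\E\,e^{\iota(X,\mu)-\iota(X)-\lambda(\mu)}\le\sum_{x,\nu}p_X(x)e^{-\lambda(\nu)}\le1 .
\]
Markov's inequality gives the first claim. Integrating it over $t$, in both directions, gives the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:coding}]
Using prefix-free codes, an integer $n\ge0$ can be sent at cost $C\log(2+n)$. A forest with $n$ vertices can be sent at cost $C(1+n)$, since there are at most $4^n$ of them. Costs add under concatenation. We apply Lemma \ref{l:barron} three times.

\smallskip
(1) Take $X$ constant and send $F$.

\smallskip
(2) To describe $\mathbf G$ from $\mathbf F$, send for each $i$ one bit saying whether $G^i=F^i$, followed by $G^i$ if not. The other direction is symmetric.

\smallskip
(3) Fix a numbering of the vertices of one representative of each isomorphism class of forests. To describe $\mathbf F$ from $T$, send $r$ and then, for each root of a piece, its number in $T$ and the index of its piece. This suffices because pieces are closed under taking descendants.

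For the other direction, consider a vertex that is a root of a piece or lies in no piece. Its parent in $T$, if it has one, lies in no piece. So it is enough to send $b$ and then, for each of these $r+b$ vertices, an integer in $\{0,\dots,b\}$ naming its parent.

In both directions the cost is at most $C(1+r+b)\log(2+m+|T|)$.
\end{proof}

\end{document}
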